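\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\lia}{\mathfrak{a}}
\newcommand{\liek}{\mathfrak{k}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liep}{\mathfrak{p}}
\newcommand{\liez}{\mathfrak{z}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\xc}{\operatorname{xc}}
\newcommand{\rk}{\operatorname{rk}_{\mathrm{psd}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Small semidefinite lifts of invariant convex sets in polar representations}
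\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52A20; 90C22; 22E46}

\begin{abstract}
We prove that the convex hull of $\SO(n)$ is the projection of a spectrahedron of size polynomial in $n$. This answers a question of Saunderson, Parrilo and Willsky, whose description has size $2^{n-1}$. The same holds for the convex hull of the orthogonal complex structures with a given orientation. We deduce that in every polar representation $\liep$ of a compact connected Lie group an invariant convex body $E$ and its section $P=E\cap\lia$ have the same semidefinite extension complexity, up to an additive term polynomial in $\dim\liep$. In particular all polar orbitopes have lifts of polynomial size. As an application we bound the complexity of the convex hull of the image of a gradient map.
\end{abstract}

\maketitle

A convex set with a complicated boundary may be the projection of a much simpler set. A \emph{lift of size $d$} of a convex subset $C$ of a real vector space $V$ is a description
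\[
C=\{y\in V:\ (y,Z)\in L \text{ for some } Z\in\mathbb S^d_+\},
\]
where $\mathbb S^d_+$ is the positive semidefinite cone in the space $\mathbb S^d$ of real symmetric $d\times d$ matrices and $L\subset V\times\mathbb S^d$ is an affine subspace. The least size of a lift is the \emph{semidefinite extension complexity} $\xc(C)\in\mathbb N\cup\{\infty\}$.

Let $\lieg=\liek\oplus\liep$ be a Cartan decomposition of a real reductive Lie algebra, let $K$ be the connected group acting on $\liep$ with Lie algebra $\liek$, and let $\lia\subset\liep$ be maximal abelian. By \cite{dadok}, every polar representation of a compact connected group has the same orbits as one of these. Let $E\subset\liep$ be a $K$-invariant convex body, i.e.\ a compact convex set, and put $P=E\cap\lia$. Biliotti, Ghigi and Heinzner \cite{bgh} showed that the faces of $E$ can be read off from those of $P$; see \cite{shi} for an extension to nontrivial copolarity. It is also known that $E$ has a lift whenever $P$ has one \cite{bkm}, and that the polar orbitopes $\conv(K\cdot p)$ are spectrahedra \cite{ks}. Is $E$ also \emph{as simple} as $P$?

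For symmetric matrices, passing from $P$ to $E$ has only polynomial cost \cite{btn,ss}. The method extends to all polar representations except two series, those with restricted root system $D_n$. There the obstacles are the orbit $\SO(n)\subset\R^{n\times n}$ and the orbit $\JJ_n^+\subset\so(2n)$ of orthogonal complex structures with positive Pfaffian. For both convex hulls $P$ is the demicube, which has a lift of linear size. Saunderson, Parrilo and Willsky \cite{spw} described $\conv\SO(n)$ by a matrix inequality of size $2^{n-1}$ for $n\ge4$. They proved that this is optimal if no projection is allowed and, using \cite{fsp}, that equivariant lifts have exponential size. They asked whether there is a lift of polynomial size. To our knowledge not even a subexponential one was known. The main result of this paper is the following.

\begin{teo}\label{main1}
There is a constant $c$ such that, for every $n\ge2$, both $\conv\SO(n)$ and $\conv\JJ_n^+$ have lifts of size at most $n^c$.
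\end{teo}

This settles the question for all polar representations.

\begin{teo}\label{main2}
There is an absolute constant $c$ such that for every $\lieg$ and every $K$-invariant convex body $E\subset\liep$
\[
\xc(P)\le\xc(E)\le\xc(P)+(1+\dim\liep)^c .
\]
Moreover every polar orbitope in $\liep$ has a lift of size at most $(1+\dim\liep)^c$.
\end{teo}

Invariant convex bodies arise in K\"ahler geometry as convex hulls of images of gradient maps $\mu_\liep:X\to\liep$ (see Section \ref{gradient}). In that case $P$ is a polytope, usually with exponentially many vertices.

\begin{teo}\label{main3}
Let $E=\conv\mu_\liep(X)$ and let $v$ be the number of vertices of $P$ in a closed Weyl chamber. Then $\xc(E)\le v+(1+\dim\liep)^c$.
\end{teo}

Theorem \ref{main1} amounts to a small certificate for the inequality $\tr(A-B)^T(A-B)\ge8$ between complex structures of opposite orientation. We first show that such certificates can be divided, up to a very small error, by a squared Euclidean distance (Section \ref{calculus}). We then reduce the dimension from $n$ to $n^{9/10}$ by random Schur complements, which gives an approximate inequality (Section \ref{reduction}). An identity of bounded degree and one more division remove the error (Section \ref{proofs}). The proof is an existence proof. The exponent it yields is large and we do not compute it.

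\section{Semidefinite calculus of kernels}\label{calculus}

A \emph{kernel} is a real function $f(A,B)$ on a product of two sets. Its \emph{psd rank} $\rk f$ is the least $d$ such that $f(A,B)=\tr(\alpha(A)\beta(B))$ for some maps $\alpha,\beta$ into $\mathbb S^d_+$, with no regularity required \cite{gpt}. Direct sums and tensor products show that $\rk$ is subadditive and submultiplicative.

From now on all objects depend on a large integer $n$. An exponent $O(1)$ is independent of $n$ and uniform in running indices, but may depend on constants fixed earlier. We write
\[
f\preceq g\quad\text{if}\quad \rk(g-f)\le n^{O(1)},\qquad\qquad |f|\preceq g\quad\text{if}\quad\pm f\preceq g .
\]
A kernel has \emph{mass} at most $\epsilon$ if it is a sum of $n^{O(1)}$ products $\phi_i(A)\psi_i(B)$ with $\sum\sup|\phi_i|\sup|\psi_i|\le\epsilon$. It is \emph{simple} if it has mass $n^{O(1)}$. We use the following rules throughout.
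\begin{enumerate}
\item[(a)] One may add $n^{O(1)}$ inequalities, and multiply a bounded number of inequalities $f_i\succeq0$. A nonnegative function of $A$ alone, or of $B$ alone, is $\succeq0$.
\item[(b)] Let $v$ be a vector of $n^{O(1)}$ simple kernels and $Q$ a positive semidefinite matrix depending only on $A$, or only on $B$. Then $v^TQv\succeq0$, because the square of a sum of $r$ products has psd rank at most $r$. In particular the Cauchy--Schwarz inequality with constant weights holds for $\preceq$.
\item[(c)] If $|f|\preceq\epsilon$ and $|g|\preceq\eta$, then $|fg|\preceq\epsilon\eta$, since
$2(\epsilon\eta\pm fg)=(\epsilon+f)(\eta\pm g)+(\epsilon-f)(\eta\mp g)$.
Hence a kernel of mass at most $\epsilon$ satisfies $|f|\preceq\epsilon$. For simple $f$, the relations $|f|\preceq\epsilon$ and $f^2\preceq\epsilon^2$ are equivalent, since $2\epsilon(\epsilon\pm f)=(\epsilon\pm f)^2+\epsilon^2-f^2$.
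\item[(d)] If $f\ge0$ depends only on $(a(A),b(B))$, where $a$ and $b$ take $n^{O(1)}$ values, then $f\succeq0$.
\end{enumerate}
We also need the theorem of Luk\'acs \cite[\S1.21]{szego}: a polynomial of degree at most $2k$ which is nonnegative on $[a,b]$ equals $p_1^2+(t-a)(b-t)p_2^2$ with $\deg p_i\le k$.

A product of $\log n$ simple kernels need not be simple. The next lemma provides a substitute. Its two ingredients come from derandomization: products along walks in an expander \cite{hlw}, and signed corrections of the error \cite{bcg}.

\begin{lemma}\label{products}
Let $\nu_1,\dots,\nu_q$, $q\le n^{O(1)}$, be kernels of mass at most $3$, and let $c>0$. There is a linear map $\Theta$ from noncommutative polynomials of degree at most $c\log n$ in letters $\xi_1,\dots,\xi_q$ to kernels, with $\Theta(1)=1$ and $\Theta(\xi_i)=\nu_i$, such that for all words $v,w$ of total length at most $c\log n$ the kernel $\Theta(w)$ is simple and
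\[
|\Theta(vw)-\Theta(v)\Theta(w)|\preceq n^{-c}.
\]
\end{lemma}

\begin{proof}
Let $M\le n^{O(1)}$ be a perfect square, at least twice the number of terms of each $\nu_i$. Normalize the scalar product of $\R^M$ so that $\one=(1,\dots,1)$ is a unit vector. Write $\nu_i=\sum c_l\phi_l\psi_l$ with $|\phi_l|,|\psi_l|\le1$, $c_l>0$ and $\sum c_l\le3$, and split the $l$-th term into $\lceil c_lM/6\rceil$ equal parts. This gives $\nu_i=\langle\one,\mathsf D_i\one\rangle$, where $\mathsf D_i$ is diagonal with entries $6\phi(A)\psi(B)$, $|\phi|,|\psi|\le1$. As $1-\phi^2\psi^2=(1-\phi^2)+\phi^2(1-\psi^2)$, every vector $x$ of simple kernels satisfies $\langle\mathsf D_ix,\mathsf D_ix\rangle\preceq36\langle x,x\rangle$.

Let $\mathsf J$ be the orthogonal projection onto $\one$. There is a symmetric stochastic matrix $\mathsf P$ with $\|\mathsf P-\mathsf J\|_\op\le1/4$ and at most $d$ nonzero entries in each row, where $d$ is an absolute constant: take a power of the Margulis expander \cite{hlw}. Fix $L=O(\log n)$ and put
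\[
\mathsf K_0=\mathsf P,\qquad \mathsf K_t=\mathsf P^{t+1}-\mathsf P^t\quad(1\le t\le L),\qquad \mathsf K_{L+1}=\mathsf J-\mathsf P^{L+1}.
\]
Then $\sum\mathsf K_t=\mathsf J$ and $\|\mathsf K_t\|_\op\le2\cdot4^{-t}$. For $w=\xi_{i_1}\cdots\xi_{i_k}$ and $t=(t_1,\dots,t_{k-1})$ set $|t|=\sum t_j$ and
\[
w[t]=\langle\one,\mathsf D_{i_1}\mathsf K_{t_1}\mathsf D_{i_2}\cdots\mathsf K_{t_{k-1}}\mathsf D_{i_k}\one\rangle,\qquad \Theta(w)=\sum_{|t|\le L}w[t].
\]
Suppose that $|t|\le3L+1$ and that at most one $t_j$ equals $L+1$. There are at most $2^{k+3L+1}=n^{O(1)}$ such $t$. For $s\le L$ a row of $\mathsf K_s$ has at most $2d^{s+1}$ nonzero entries. So each vector obtained by applying the factors of $w[t]$ to $\one$, one at a time, has simple entries. Estimating these vectors successively by (b) gives $|w[t]|\preceq12^k4^{-|t|}$.

Since $\sum\mathsf K_t=\mathsf J$, the product $\Theta(v)\Theta(w)$ is the sum of the $(vw)[t]$ for which the indices inside $v$ have sum at most $L$, the indices inside $w$ have sum at most $L$, and the connecting index is arbitrary. The terms with $|t|\le L$ add up to $\Theta(vw)$. If $k$ is the length of $vw$, the others are bounded by $12^k\sum_{|t|>L}4^{-|t|}\le24^k2^{-L}$. This is at most $n^{-c}$ for a suitable $L$.
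\end{proof}

We apply the lemma to polynomials whose number of monomials and coefficients are $n^{O(1)}$, with exponents fixed before $c$ is chosen. On these, $\Theta$ is multiplicative up to any prescribed negative power of $n$.

\begin{prop}\label{division}
Let $z=a(A)-b(B)\in\R^N$ with $N,\ \|a\|,\ \|b\|\le n^{O(1)}$, and suppose that $\tau=\sum z_i^2$ satisfies $\tau\succeq1/2$. For every $c>0$ there is a simple kernel $\Gamma$ such that $|1-\Gamma\tau|\preceq n^{-c}$.
\end{prop}

\begin{proof}
Round the coordinates of $a$ and $b$ to multiples of a large negative power of $n$. This changes $\tau$ into a kernel $\hat\tau\succeq1/3$, and the mass of $\tau-\hat\tau$ is as small a power of $n$ as we wish. If $|1-\Gamma\hat\tau|\preceq1$, then $\Gamma^2\preceq9\Gamma^2\hat\tau^2\preceq36$, so $\Gamma(\tau-\hat\tau)$ is equally small. Hence we may assume that $a,b$ are rounded and $\tau\succeq1/3$.

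\emph{Step 1: tests of bounded mass.} As in \cite{ams}, let $\omega$ run over a $4$-wise independent family of $N^{O(1)}$ vectors in $\{\pm1\}^N$, and put $y_\omega=\langle\omega,z\rangle$. Then $\EE y_\omega^2=\tau$ and $\EE y_\omega^4=3\tau^2-2\sum z_i^4\preceq3\tau^2$. For $-1\le j\le O(\log n)$ set
\[
t_j=8^{-j}\tau,\qquad x_\omega=8^{-j}y_\omega^2,\qquad \nu_j=\EE\frac{x_\omega}{1+x_\omega}.
\]
Both $\langle\omega,a\rangle$ and $\langle\omega,b\rangle$ take $n^{O(1)}$ values. The formula $(1+y^2)^{-1}=\int_0^\infty e^{-s}\cos(sy)\,ds$, the addition formula for the cosine and Carath\'eodory's theorem show that $\nu_j$ has mass at most $3$. By (d),
\begin{equation}\label{tests}
0\preceq\nu_j\preceq1,\qquad 0\preceq t_j-\nu_j\preceq3t_j^2,\qquad t_j^2\preceq\nu_j(t_j+3t_j^2).
\end{equation}
For the last inequality one averages, over pairs $x=x_\omega$ and $x'=x_{\omega'}$, the inequality $2xx'\le xx'\big(\frac{1+x'}{1+x}+\frac{1+x}{1+x'}\big)$.

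\emph{Step 2: an inverse at one scale.} Fix $j$, and put $t=t_j$ and $H=H_j=(t-\frac1{96})(\frac13-t)$. Write $f\preceq_Hg$ if $f+\Sigma H\preceq g$ for some simple $\Sigma\succeq0$. Such inequalities can be added, and multiplied by squares of simple kernels. By Luk\'acs' theorem they include every fixed polynomial inequality in $t$ valid on $[\frac1{96},\frac13]$. We construct a simple $\Gamma_j$ with
\begin{equation}\label{local}
(1-\Gamma_jt_j)^2\preceq_Hn^{-2c-2}.
\end{equation}

Put $h_s=8^{s+3}\nu_{j+s+3}$, $e_0=1-h_0$, and $e_s=h_{s-1}-h_s$ for $s\ge1$. By \eqref{tests}, $0\preceq t-h_s\preceq3t^2\,8^{-s-3}$. Hence $e_0^2\preceq1-2t+1.02\,t^2$, and $|e_s|\preceq3t^2\,8^{-s-2}$ for $s\ge1$. Therefore
\[
e_s^2\preceq_H\epsilon_s^2,\qquad\text{where }\epsilon_0=0.99\text{ and }\epsilon_s=8^{-s-2}\text{ for }s\ge1 .
\]
Let $\theta=0.995$ and $c_s=\epsilon_s\theta^{-s-1}$. Then $\gamma=\sum c_s<1$ and $\epsilon_s\le\theta^s$.

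Let $\hat e_s$ be obtained from $e_s$ by replacing each $\nu_i$ with the letter $\xi_i$. Define $u_0=1$ and $u_w=\sum_{s<w}\hat e_su_{w-1-s}$ for $1\le w\le S=O(\log n)$. The polynomial $u_w$ has degree at most $w$, and its number of monomials and its coefficients are $e^{O(w)}$. So by Lemma \ref{products} we may choose $\Theta$ such that the simple kernels $U_w=\Theta(u_w)$ satisfy
\[
U_w=V_w+E_w,\qquad V_w=\sum_{s<w}e_sU_{w-1-s},\qquad \sum_{w=1}^SE_w^2\preceq(1-\gamma)\theta^{2S}.
\]
By Cauchy--Schwarz, $U_w^2\preceq\gamma^{-1}V_w^2+(1-\gamma)^{-1}E_w^2$ and
\[
\gamma^{-1}V_w^2\preceq\sum_{s<w}c_s^{-1}e_s^2U_{w-1-s}^2\preceq_H\sum_{s<w}c_s\theta^{2s+2}U_{w-1-s}^2 .
\]
Multiply by $\theta^{-2w}$ and sum. For $\Upsilon=\sum_{w=0}^S\theta^{-2w}U_w^2$ we get $\Upsilon\preceq_H\gamma\Upsilon+2$. Thus $U_w^2\preceq_H2(1-\gamma)^{-1}\theta^{2w}$.

Set $\Gamma_j=\sum_{w=0}^SU_w$. Since $1-h_S=\sum_{s\le S}e_s$, the recursion gives
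\[
1-\Gamma_jt=\sum_{\substack{s,w\le S\\ s+w\ge S}}e_sU_w-\sum_{w=1}^SE_w-\sum_{w=0}^S(t-h_S)U_w .
\]
There are $O(S^2)$ terms, and the square of each is $\preceq_HO(\theta^{2S})$. So \eqref{local} holds for a suitable $S$.

\emph{Step 3: a partition of unity.} Choose $\bar\jmath=O(\log n)$ with $t_{\bar\jmath}\preceq1/24$. Fix the kernels $\Gamma_j$, and the multipliers $\Sigma$ in \eqref{local}, for $0\le j\le\bar\jmath$. Let $\epsilon$ be a negative power of $n$, to be chosen last. Write $f\lessapprox g$ if $f\preceq g+\epsilon n^{c'}$ with $c'$ independent of $\epsilon$.

There is a polynomial $p$ of degree $O(\log n)$ with $0\le p\le1$ on $[0,1]$, $p\ge1-\epsilon$ on $[0,\frac1{12}]$ and $p\le\epsilon$ on $[\frac16,1]$. Indeed, take a tail of the binomial distribution and use Hoeffding's inequality. The four polynomials
\[
1-p^2,\quad 1-(1-p)^2,\quad \epsilon-p^2(\xi-\tfrac16),\quad \epsilon-(1-p)^2(\tfrac1{12}-\xi)
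\]
are nonnegative and bounded on $[0,1]$. Write each as $p_1^2+\xi(1-\xi)p_2^2$. The $p_i$ have degree $O(\log n)$ and are bounded on $[\frac14,\frac34]$, so their coefficients are $n^{O(1)}$. Apply Lemma \ref{products} again with sufficient accuracy, and put $\Lambda_j=\Theta(p(\xi_j))$. Since $\nu_j(1-\nu_j)\succeq0$, we obtain $\Lambda_j^2\preceq2$, $(1-\Lambda_j)^2\preceq2$ and
\[
\Lambda_j^2(\nu_j-\tfrac16)\lessapprox0,\qquad(1-\Lambda_j)^2(\tfrac1{12}-\nu_j)\lessapprox0 .
\]
The first of these and the last inequality in \eqref{tests} give $\Lambda_j^2t_j^2\lessapprox\frac13\Lambda_j^2t_j$. Using $t_j^2\succeq\frac23t_j-\frac19$ and $\nu_j\preceq t_j$ we conclude that
\begin{equation}\label{cutoff}
\Lambda_j^2(t_j-\tfrac13)\lessapprox0,\qquad(1-\Lambda_j)^2(\tfrac1{12}-t_j)\lessapprox0\qquad(-1\le j\le\bar\jmath).
\end{equation}
As $t_{j-1}=8t_j$, it follows that the squares of $\Lambda_{-1}$, of $1-\Lambda_{\bar\jmath}$ and of $\Lambda_{j-1}(1-\Lambda_j)$ are all $\lessapprox0$. Put $W_j=\Lambda_j(1-\Lambda_{j-1})$. Then $\Lambda_j-\Lambda_{j-1}=W_j-\Lambda_{j-1}(1-\Lambda_j)$, and telescoping gives $(1-\sum_{j=0}^{\bar\jmath}W_j)^2\lessapprox0$.

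Multiplying the first inequality of \eqref{cutoff} for $j$ by the second one for $j-1$ gives $-W_j^2H_j\lessapprox0$. So \eqref{local} yields $W_j^2(1-\Gamma_jt_j)^2\lessapprox4n^{-2c-2}$. Finally let $\Gamma=\sum_j8^{-j}W_j\Gamma_j$. Then
\[
1-\Gamma\tau=\Big(1-\sum_jW_j\Big)+\sum_jW_j(1-\Gamma_jt_j),
\]
and the claim follows if $\epsilon$ is small enough.
\end{proof}

\section{Reduction of orthogonal complex structures}\label{reduction}

Let $\JJ_n=\{A\in\OO(2n):A^T=-A\}$, with components $\JJ_n^\pm$ given by the sign of the Pfaffian. Kernels are now defined on pairs $(A,B)\in\JJ_n^-\times\JJ_n^+$. The Frobenius norm of a matrix $M$ is $\|M\|$, and its symmetric and skew parts are $M^s$ and $M^a$. Put
\[
D=A^TB-1,\qquad T=\tfrac14D^TD=\tfrac14DD^T=-\tfrac12D^s=\tfrac14(2+AB+BA).
\]
The operator $T$ commutes with $A$. So it is Hermitian on $(\R^{2n},A)\cong\C^n$, with eigenvalues $t_1,\dots,t_n\in[0,1]$. We have
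\begin{equation}\label{traces}
\tau:=\sum t_i=\tfrac18\|A-B\|^2,\quad\sum t_i^2=\tfrac18\|D^s\|^2,\quad\tr D=-4\tau,\quad\tr AD=0 .
\end{equation}
The Pfaffian vanishes somewhere on the segment from $A$ to $B$. Hence $A^TB$ has the eigenvalue $-1$, that is, some $t_i$ equals $1$. For $0<\delta\le1$ the kernel
\[
\Phi_{n,\delta}=\sum t_i^2+\delta(1+\tau)-1=q(D)+\delta-1,\qquad q(M):=\tfrac18\big(\|M^s\|^2+\delta\|M\|^2\big),
\]
is therefore at least $\delta$. It is symmetric in $A$ and $B$. Our aim in this section is to prove $\Phi_{n,1/32}\succeq0$.

We use an analogue for complex structures of Neretin's maps between unitary groups \cite{neretin}. Let $m<n$, write $\R^{2n}=\R^{2(n-m)}\oplus\R^{2m}$, and let $\iota$ be the inclusion of the second summand. Let $J_0$ be the standard complex structure of the first summand. Put $Z=J_0\oplus0$ and $\Pi=Z^TZ=1-\iota\iota^T$. Call $A\in\JJ_n$ \emph{regular} if $1+ZA$ is invertible. Almost every $A$ is regular, since $(-J_0)\oplus A'$ is regular for all $A'\in\JJ_m$. For regular $A$ set
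\[
S(A)=(1+ZA)^{-1},\quad N(A)=S(A)-1,\quad R(A)=S(A)\iota,\quad F(A)=\iota^TAR(A).
\]

\begin{lemma}\label{schur}
Let $A,B\in\JJ_n$ be regular and $D=A^TB-1$. Then
\begin{enumerate}
\item $F(A)^TF(B)-1=R(A)^TDR(B)$ and $R(B)=R(A)+N(A)DR(B)$;
\item $F(A)\in\JJ_m$, and $\Pf F(A)=\pm\Pf A$ with a sign independent of $A$;
\item $R(A)R(A)^T=1+N(A)+N(A)^T$ and $\tr(AN(A))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $R=\iota-ZAR$ we get $R=\Pi R+\iota$ and $AR=ZR+\iota F$. Hence
\begin{gather*}
R(A)^TA^TBR(B)=R(A)^T\Pi R(B)+F(A)^TF(B),\\
R(A)^TR(B)=R(A)^T\Pi R(B)+1 .
\end{gather*}
Subtracting gives the first identity in (1). The second follows from $(1+ZA)R(B)=\iota-ZADR(B)$ and $N(A)=-S(A)ZA$.

Taking $B=A$ shows that $F(A)$ is orthogonal. In block notation $F(A)=A_{22}-A_{21}(A_{11}-J_0)^{-1}A_{12}$ is a Schur complement of $A-Z$. So it is skew, and $\Pf(A-Z)=\Pf(A_{11}-J_0)\Pf F(A)$. Let $I$ be the inclusion of the first summand. Expanding the Pfaffian of $\left(\begin{smallmatrix}A&I\\-I^T&J_0\end{smallmatrix}\right)$ along either diagonal block gives $\Pf J_0\,\Pf(A-Z)=\Pf A\,\Pf(J_0-A_{11})$. This proves (2).

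For (3), note that $(1+ZA)(S+S^T-1)(1+ZA)^T=1-ZZ^T=\iota\iota^T$, and that $AS=(Z-A)^{-1}$ is skew.
\end{proof}

From now on $m=\lceil n^{9/10}\rceil$, and $\JJ_n$ carries the $\OO(2n)$-invariant probability measure.

\begin{lemma}\label{typical}
There is an absolute constant $C_0$ such that, with probability at least $1-1/n$, all entries of $N(A)$ have absolute value at most $m^{-2/5}$ and $\|R(A)\|_\op^2\le C_0n/m$.
\end{lemma}

\begin{proof}
Apply the construction to eliminate all but $k$ of the $n-m$ coordinate complex lines in the first summand. This produces $A'\in\JJ_{m+k}$, which is uniformly distributed because the construction is $\OO(2m+2k)$-equivariant. By the formula for the inverse of a block matrix, the block of $S(A)$ on the surviving coordinates is $S(A')$. The first $2k$ rows of $N(A')$ are
\begin{equation}\label{rows}
-(1+J_0A'_{11})^{-1}J_0\,(A'_{11},\ A'_{12}),
\end{equation}
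and the other rows vanish.

Every entry of $N(A)$ is seen in this way with $k=2$. Each column of $A'$ is uniform on a unit sphere of dimension $2m+2$. So all entries of $A'$ are at most $m^{-0.45}$ in absolute value, outside an event of probability $e^{-\Omega(m^{0.1})}$. Now \eqref{rows} and a union bound give the first assertion.

For the second take $k=1$. Then $A'_{11}=uJ_0$, where $u\in[-1,1]$ has density at most $\frac m2(1-u^2)^{m-1}$. The rows of $A'_{12}$ have squared norm $1-u^2$. By \eqref{rows}, an entry $r$ of the block $\Pi R(A)$ satisfies $r^2\le(1+u)/(1-u)$. With $p=m-1$ this gives $\EE r^{2p}\le4^m$.

The law of $\Pi R(A)$ is invariant under $\operatorname{U}(n-m)\times\OO(2m)$. Thus $r$ has the law of $\langle x,\Pi R(A)y\rangle$, with $x,y$ independent uniform unit vectors in the two summands. Therefore
\[
\EE r^{2p}\ge\EE x_1^{2p}\cdot\EE y_1^{2p}\cdot\EE\|\Pi R(A)\|_\op^{2p}.
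\]
On the unit sphere of $\R^d$ we have $\EE x_1^{2p}=\prod_{i<p}\frac{2i+1}{d+2i}\ge\big(\frac p{e(d+2p)}\big)^p$. Hence $\EE\|\Pi R(A)\|_\op^{2p}\le(Cn/m)^p$ for an absolute constant $C$. Markov's inequality and $\|R\|_\op^2=1+\|\Pi R\|_\op^2$ complete the proof.
\end{proof}

Let $\mathcal E\subset\JJ_n$ be the event in the lemma, and put
\[
\chi(A)=\max\{0,\,1-n^4\operatorname{dist}(A,\mathcal E)\},\qquad\zeta=2m^{-2/5},\qquad\rho=2C_0n/m .
\]
On $\mathcal E$ we have $\|S\|_\op\le3n$. So on the support of $\chi$ every $A$ is regular, the entries of $N(A)$ are bounded by $\zeta$, and $\|R(A)\|_\op^2\le\rho$.

For $g\in\OO(2n)$ put $A_g=gAg^T$ and abbreviate
\[
\chi=\chi(A_g),\qquad R=g^TR(A_g),\qquad N=g^TN(A_g)g,
\]
with $R$ and $N$ set to zero when $\chi=0$. The same objects for $B$ carry a prime. Let $\EE$ denote the Haar average over $g$.

\begin{lemma}\label{average}
For $A\in\JJ_n$ and a real $2n\times2n$ matrix $M$, put $\|M\|_A^2=\|M\|^2+(\tr M)^2+(\tr AM)^2$. Then, with absolute implied constants,
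\begin{gather*}
|\EE\chi\langle M,N_1MN_2\rangle|\le9\zeta^2\|M\|_A^2\qquad\text{for }N_1,N_2\in\{N,N^T\},\\
\EE\chi\|R^TMR\|^2\le\|M\|^2+O(\zeta)\|M\|_A^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\mathcal U\cong\operatorname{U}(n)$ be the stabilizer of $A$. Replacing $g$ by $gu$, $u\in\mathcal U$, preserves $\chi$ and conjugates $N$ by $u$. So the operators
\[
\mathcal L(M)=\EE\chi N_1MN_2,\qquad\mathcal C(M)=\EE\chi\langle N,M\rangle N
\]
commute with conjugation by $\mathcal U$. The invariant matrices form the plane $\mathcal I$ spanned by $1$ and $A$. Its complement $\mathcal I^\perp$ is a sum of irreducible modules of dimensions $n^2-1$ and $n(n\pm1)$. Thus both operators preserve $\mathcal I$ and $\mathcal I^\perp$, and their singular values on $\mathcal I^\perp$ have multiplicity at least $n^2/2$.

The operator $\mathcal C$ is positive semidefinite, with trace at most $4n^2\zeta^2$. So its eigenvalues on $\mathcal I^\perp$ are at most $8\zeta^2$. By Lemma \ref{schur}(3) its trace on $\mathcal I$ is $\EE\chi(\tr N)^2/2n\le2n\zeta^2$. Hence its Hilbert--Schmidt norm is at most $6n\zeta^2$. The operator $\mathcal L$ has the same Hilbert--Schmidt norm, since both are rearrangements of the tensor $\EE\chi N\otimes N$. So $\mathcal L$ has operator norm at most $9\zeta^2$ on $\mathcal I^\perp$ and at most $6n\zeta^2$ on $\mathcal I$. The projection of $M$ to $\mathcal I$ has squared norm $((\tr M)^2+(\tr AM)^2)/2n$. The first inequality follows.

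For the second, write $\|R^TMR\|^2=\langle M,QMQ\rangle$ with $Q=RR^T$. Where $\chi>0$ we have $Q=1+N+N^T$. The matrix $\EE\chi(N+N^T)$ is symmetric and $\mathcal U$-invariant, hence a scalar of size at most $2\zeta$. The terms quadratic in $N$ were estimated above.
\end{proof}

\begin{prop}\label{approximate}
$\Phi_{n,1/32}\succeq0$.
\end{prop}

\begin{proof}
Put $\beta=n^{-1/8}$. We claim that for large $n$, uniformly in $0<\delta\le1/32$,
\begin{equation}\label{recursion}
\rk\Phi_{n,\delta+3\beta}\le n^{O(1)}\rk\Phi_{m,\delta}.
\end{equation}

\emph{Step 1: finitely many rotations.} The function $\chi$ and the entries of $\chi N\otimes N$ and of $\chi RR^T\otimes RR^T$ are bounded Lipschitz functions of $A$, with constants $n^{O(1)}$ independent of $g$. The set $\JJ_n$ has an $n^{-c}$-net of cardinality $\exp(O(n^2\log n))$. By Hoeffding's inequality, for any fixed $c$ there is a family of $n^{O(1)}$ elements $g$ whose averages $\EE'$ of all these functions are within $n^{-c}$ of the Haar averages, for every $A\in\JJ_n$. We take $c$ large and set
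\[
\Psi=\EE'\,\chi\chi'\,\Phi_{m,\delta}\big(F(A_g),F(B_g)\big).
\]
By Lemma \ref{schur}(2), $F(A_g)$ and $F(B_g)$ have opposite orientations. Therefore $\rk\Psi\le n^{O(1)}\rk\Phi_{m,\delta}$.

\emph{Step 2: comparison with $\Phi_{n,\delta}$.} Where $\chi\chi'>0$, Lemma \ref{schur}(1) gives
\[
D_g:=F(A_g)^TF(B_g)-1=R^TDR+R^TDNDR' .
\]
Put $\eta=\rho\zeta=O(n^{-0.26})$. We apply Cauchy--Schwarz to $q$, and then rule (b) once for $R$ and once for $R'$. This gives
\[
\chi\chi'q(D_g)\preceq(1+\eta)\,\chi\,q(R^TDR)+\frac{\rho^2}{\eta}\,\chi\,\|DND\|^2 .
\]
The right hand side is a polynomial of degree four in the entries of $D$, with coefficients depending only on $A$ and $g$. By Step 1, its averages $\EE'$ and $\EE$ differ by a kernel of mass at most $1/n$.

The inequalities of Lemma \ref{average} are quadratic in $M$, with coefficients depending only on $A$. By (b) they hold for $\preceq$ when $M$ is $D^s$ or $D^a$. For these two matrices \eqref{traces} gives $\|M\|_A^2\preceq16(1+\tau)^2$. Moreover $M\mapsto R^TMR$ commutes with transposition, and $\|DND\|^2=4\langle D^s,N^TD^sN\rangle$. Hence
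\[
\EE\chi\,q(R^TDR)\preceq q(D)+O(\zeta)(1+\tau)^2,\qquad\EE\chi\|DND\|^2\preceq O(\zeta^2)(1+\tau)^2 .
\]
Since $q(D)\preceq2\tau$, we get $\EE'\chi\chi'q(D_g)\preceq q(D)+O(\eta)(1+\tau)^2$. Also $\EE'\chi\chi'\succeq\EE'\chi+\EE'\chi'-1\succeq1-4/n$. Altogether, for large $n$,
\begin{equation}\label{quadratic}
\Psi\preceq\Phi_{n,\delta}+\beta^2(1+\tau)^2 .
\end{equation}

\emph{Step 3: removing the quadratic term.} Let $f=\Phi_{n,\delta+2\beta}$. As $\Phi_{n,\delta}+1\succeq0$,
\[
(1+\beta\tau)^2f\succeq\Phi_{n,\delta}-2\beta\tau-\beta^2\tau^2+2\beta(1+\tau)(1+\beta\tau)^2\succeq\Phi_{n,\delta}+\beta^2(1+\tau)^2 .
\]
The last step compares coefficients of powers of $\tau$. Now $1+\beta\tau$ is a squared distance as in Proposition \ref{division}, and $f$ is simple. So there is a simple $\Gamma$ with $|(1-\Gamma^2(1+\beta\tau)^2)f|\preceq\beta$. With \eqref{quadratic} this gives
\[
\Gamma^2\Psi\preceq\Gamma^2(1+\beta\tau)^2f\preceq f+\beta\preceq\Phi_{n,\delta+3\beta},
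\]
which proves \eqref{recursion}.

\emph{Step 4: iteration.} For fixed $n$ the kernel $\Phi_{n,1/64}$ has finite psd rank. Indeed, partition $\JJ_n^\pm$ into finitely many small pieces. On each product of pieces the kernel is a constant $\ge1/64$ plus a kernel of mass at most $1/64$.

Put $n_0=n$ and $n_{i+1}=\lceil n_i^{9/10}\rceil$, and stop when $n_i$ falls below a large constant. Before that point $n_{i+1}\le n_i^{0.91}$. So, over the steps performed, $\sum3n_i^{-1/8}\le1/64$ and $\prod n_i\le n^{12}$. Iterating \eqref{recursion} gives $\rk\Phi_{n,\delta}\le n^{O(1)}$ for some $\delta\le1/32$. Finally $\Phi_{n,\delta}\preceq\Phi_{n,1/32}$.
\end{proof}

\section{Proof of the main results}\label{proofs}

We keep the notation of Section \ref{reduction} and put
\[
\ell=\tau-1=\tfrac12(n-2)-\tfrac14\langle A,B\rangle .
\]

\begin{prop}\label{exact}
The kernel $\ell$ on $\JJ_n^-\times\JJ_n^+$ has psd rank $n^{O(1)}$.
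\end{prop}

\begin{proof}
For fixed polynomials $f,g$ write
\[
[f]=\sum_if(t_i),\qquad[f,g]=\sum_{i\ne j}f(t_i)g(t_j),\qquad\kappa=[t(1-t)].
\]
Choose a unitary basis of $(\R^{2n},A)$ as a function of $A$. The map $H=\frac14(AB-BA)$ is skew, anticommutes with $A$, commutes with $T$, and satisfies $H^TH=T(1-T)$. So $Hu=h\bar u$ for a complex skew-symmetric matrix $h$ with $hh^*=T(1-T)$. The real and imaginary parts of the entries of $T$ and $h$ are simple kernels.

Suppose $f\ge0$ on $[0,1]$. By Luk\'acs' theorem $f(T)=p_1(T)^2+p_2(T)hh^*p_2(T)$. Thus $f(T)=\sum uu^*$, a sum over $2n$ vectors $u$ with simple entries. If likewise $g(T)=\sum vv^*$, then
\begin{equation}\label{wedge}
[f]=\sum\|u\|^2\succeq0,\qquad[f,g]=\sum\|u\wedge v\|^2\succeq0 .
\end{equation}
For every complex skew-symmetric matrix $k$ and vector $u$,
\[
\tfrac12\|k\|^2\|u\|^2-\|k\bar u\|^2=\sum_{a<b<c}|k_{ab}u_c+k_{bc}u_a+k_{ca}u_b|^2 .
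\]
Take $k=Th$, the matrix of $TH$, and sum over the vectors $u$ with $\sum uu^*=T$. We get $\frac12[t^3(1-t)][t]\succeq[t^4(1-t)]$, that is, $[t^4(1-t)]\preceq[t^3(1-t),t]$. Therefore
\[
\kappa\,[t^3]=[t^4(1-t)]+[t^3,t(1-t)]\preceq[t^3(1-t),t]+[t^2,t(1-t)]\preceq\tfrac34[t,t].
\]
In the last step we used \eqref{wedge}, the bound $t^2(1-t)\le\frac14$, and the identity
\[
[t,t]-2[t^2,t(1-t)]=[t^2,t^2]+[t(1-t),t(1-t)] .
\]
Now $[t^3]-\tau+2\kappa=[t(1-t)^2]\succeq0$ and $[t,t]=\tau\ell+\kappa$. Hence
\begin{equation}\label{universal}
\tfrac34\tau\ell\succeq\kappa\big(\tfrac14+\ell-2\kappa\big).
\end{equation}

Proposition \ref{approximate} says that $\kappa\preceq\frac{33}{32}\ell+\frac1{16}$. Since $\kappa\succeq0$, this gives $\tau\succeq0.9$. It also gives $\frac14+\ell-2\kappa\succeq\frac18-\frac{17}{16}\ell\succeq-3\ell^2$. As $\kappa\preceq\tau$, \eqref{universal} becomes $\tau(\ell+4\ell^2)\succeq0$. Consequently
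\[
\mathcal M_+:=\tau^6\ell=\tau(\ell+4\ell^2)+\tau\ell^2(1+\tau+\tau^2+\tau^3+\tau^4-4)\succeq0,
\]
because $\sum_{i\le4}0.9^i>4$.

It remains to cancel the power of $\tau$ without making an error. Put $\mathcal M_-=(1+\tau+\dots+\tau^5)\ell^2\succeq0$ and $\mathcal M=\mathcal M_++\mathcal M_-$. Then $\ell=\mathcal M_+-\mathcal M_-$. Since $\tau^6\succeq\frac12\tau^i$ for $i\le5$,
\[
\tau^8\ell=\mathcal M_++\tau^6(1+\tau)\ell^2\succeq\tfrac1{12}\mathcal M .
\]
By Proposition \ref{division} there is a simple $\Gamma$ such that $\Delta=1-\Gamma^8\tau^8$ satisfies $|\Delta|\preceq n^{-9}$. Since $0\preceq\tau\preceq n$, we have $n^8\Gamma^8\succeq\Gamma^8\tau^8\succeq\frac12$. Therefore, for large $n$,
\[
\ell=\Gamma^8\tau^8\ell+\Delta\mathcal M_+-\Delta\mathcal M_-\succeq\Big(\frac1{24\,n^8}-\frac1{n^9}\Big)\mathcal M\succeq0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
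For each $n$ both sets are spectrahedra \cite{spw,ks}, so we may assume that $n$ is large. Write $\ell(A,B)=\tr(\alpha(A)\beta(B))$ with $\alpha,\beta$ valued in $\mathbb S^d_+$ and $d\le n^{O(1)}$. As in \cite{gpt}, let $Q$ be the set of $Y\in\so(2n)$ with $\|Y\|_\op\le1$ for which some $Z\in\mathbb S^d_+$ satisfies the linear equations
\[
\tfrac12(n-2)-\tfrac14\langle A,Y\rangle=\tr(\alpha(A)Z)\qquad\text{for all }A\in\JJ_n^- .
\]
Then $Q$ has a lift of size $d+4n$, and $\conv\JJ_n^+\subset Q$. Moreover $Q$ is contained in the $\SO(2n)$-invariant set
\[
Q'=\{Y:\ \|Y\|_\op\le1,\ \langle A,Y\rangle\le2(n-2)\text{ for all }A\in\JJ_n^-\}.
\]
Conjugate $Y\in Q'$ into block diagonal form, with blocks $y_i\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $|y_i|\le1$, and $\sum\epsilon_iy_i\le n-2$ for all sign vectors $\epsilon$ with $\prod\epsilon_i=-1$. These inequalities define the demicube, the convex hull of the sign vectors with product $1$ \cite{jeroslow}. So $Y\in\conv\JJ_n^+$, and $Q=\conv\JJ_n^+$.

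For $a\in\OO(n)$ put $J_a=\left(\begin{smallmatrix}0&a\\-a^T&0\end{smallmatrix}\right)$. Its Pfaffian is $\det a$, up to a sign depending only on $n$. If $\det a=-1$ and $\det b=1$, then $n-2-\langle a,b\rangle=2\ell(J_a,J_b)$. So this kernel has psd rank $n^{O(1)}$ as well. The argument above now applies to $\conv\SO(n)$, with diagonalization under $\SO(n)\times\SO(n)$.
\end{proof}

We turn to a general polar representation. Let $\liez$ be the part of $\liep$ central in $\lieg$, and let $Y_\liez$ be the component of $Y\in\liep$ in $\liez$. Fix a closed Weyl chamber $\lia_+$, and let $\varpi_1,\dots,\varpi_r$ span the edges of $\lia_+\cap[\lieg,\lieg]$. Put $\sigma_j(Y)=\max_{k\in K}\langle k\cdot\varpi_j,Y\rangle$. By Kostant's convexity theorem \cite{kostant}, $\sigma_j(Y)=\langle\varpi_j,Y^+\rangle$, where $Y^+$ is the point of $K\cdot Y$ in $\lia_+$. By the same theorem, for $p\in\lia_+$,
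\begin{equation}\label{kostant}
\conv(K\cdot p)=\{Y\in\liep:\ Y_\liez=p_\liez,\ \ \sigma_j(Y)\le\langle\varpi_j,p\rangle\text{ for all }j\}.
\end{equation}

\begin{lemma}\label{epigraph}
The epigraph of each $\sigma_j$ has a lift of size at most $(1+\dim\liep)^c$, with $c$ absolute.
\end{lemma}

\begin{proof}
Each $\varpi_j$ lies in a simple ideal, so we may assume that $\lieg$ is simple. If $\conv(K\cdot\varpi_j)$ has a lift of size $d$, then the epigraph of its support function $\sigma_j$ has a lift of size $d+1$. Indeed, after restricting to a face of $\mathbb S^d_+$ the lift is strictly feasible, and semidefinite duality applies. There are only finitely many exceptional algebras, and they are covered by \cite{ks}.

Let $\lieg$ be classical. In its standard representation, viewed as a real representation of dimension $q=O(\dim\liep)$, the space $\liep$ acts by symmetric matrices. In the usual coordinates, $x\in\lia$ has the eigenvalues $x_i$ if the restricted root system is of type $A$. Otherwise it has the eigenvalues $\pm x_i$ and possibly $0$. The $x_i$ occur with equal multiplicities.

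Except for the last two vertices of a diagram of type $D_n$, the function $\langle\varpi_j,x\rangle$ is a positive multiple of $x_1+\dots+x_j$. Then $\sigma_j(Y)$ is a multiple of the sum of a fixed number of the largest eigenvalues of $Y$. Its epigraph has a lift of size $2q+1$ by \cite[\S4.2]{btn}.

Type $D_n$ occurs for $\so(n,n)$ and $\so(2n,\C)$. The two remaining $\varpi_j$ are multiples of $(1,\dots,1,\pm1)$. Their orbits are, up to scale, the two components of $\OO(n)$ and of $\JJ_n$ respectively. In each case the two components are linearly equivalent, so Theorem \ref{main1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
As $P$ is a linear section of $E$, we have $\xc(P)\le\xc(E)$. Since $E$ is the union of the sets $\conv(K\cdot p)$ with $p\in P\cap\lia_+$, \eqref{kostant} gives
\begin{equation}\label{transfer}
E=\{Y:\ \exists\,p\in P\cap\lia_+\text{ with }Y_\liez=p_\liez\text{ and }\sigma_j(Y)\le\langle\varpi_j,p\rangle\text{ for all }j\}.
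\end{equation}
This is the scheme used for symmetric matrices in \cite{btn,ss}. It involves a lift of $P$, the $r\le\dim\liep$ inequalities of the chamber, and $r$ epigraphs. Sizes add under intersection and do not increase under projection, so Lemma \ref{epigraph} gives the upper bound. The statement on orbitopes follows in the same way from \eqref{kostant}.
\end{proof}

\section{Lifts associated with a gradient map}\label{gradient}

Let a compact connected group $U$ act on a K\"ahler manifold with momentum map $\mu$, and suppose that the action extends holomorphically to $U^\C$. Let $G=K\exp\liep\subset U^\C$ be a connected compatible subgroup, and let $X$ be a compact $G$-stable subset of the manifold. Projecting $\mu$ to $\liep$ gives the $K$-equivariant gradient map $\mu_\liep:X\to\liep$. Set $E=\conv\mu_\liep(X)$. By \cite[Lemma 1.1 and Proposition 3.1]{bgh}, $P=E\cap\lia$ is a polytope, spanned by the projections to $\lia$ of the images of the fixed points of $\exp\lia$ in $X$.

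\begin{proof}[Proof of Theorem \ref{main3}]
Let $p_1,\dots,p_v$ be the vertices of $P$ in $\lia_+$. Then $E$ is the convex hull of the orbits $K\cdot p_i$. Let $Y=\sum\lambda_iY_i$ be a convex combination with $Y_i\in\conv(K\cdot p_i)$, and put $p=\sum\lambda_ip_i$. Then $Y_\liez=p_\liez$, and $\sigma_j(Y)\le\langle\varpi_j,p\rangle$ by convexity of $\sigma_j$. So \eqref{transfer} remains valid when $P\cap\lia_+$ is replaced by its subset $\conv\{p_1,\dots,p_v\}$. This polytope is the image of a simplex with $v$ vertices, and hence has a lift of size $v$. Lemma \ref{epigraph} completes the proof.
\end{proof}

\end{document}
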